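\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\vt}{\vartheta}
\newcommand{\ls}{\lesssim}

\begin{document}

\title{The Vortex-Wave equation as the limit of the Euler equation: several vortices and a rate of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study solutions of the planar Euler equation whose initial vorticity is the sum of an arbitrary ambient vorticity in $L^1\cap L^\infty$ and $N$ blobs concentrated at scale $\epsilon$. The ambient vorticity may overlap the blobs and need not be continuous. We prove that the whole family converges to a Lagrangian solution of the Vortex-Wave equation, as long as the point vortices do not collide, with error $O(|\log\epsilon|^5\epsilon^{\exp(-Ct)})$. Apart from the logarithm this is the modulus of continuity given by Yudovich's theory when no vortex is present, and the initial exponent $1$ cannot be improved. For vortices of one sign, nothing is assumed about the shape, support or height of the blobs.
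\end{abstract}

\section{Introduction}

The vorticity $w$ of an ideal incompressible fluid filling the plane obeys
\begin{equation}\label{euler}
\partial_tw+v\cdot\nabla w=0,\qquad v=K*w,\qquad K=\nabla^\perp G,\qquad G(x)=\tfrac1{2\pi}\log|x|.
\end{equation}
If $w\in L^1\cap L^\infty$, then $K*w$ is bounded and log-Lipschitz, with constants controlled by $\|w\|_{L^1\cap L^\infty}$. This is the basis of Yudovich's theorem \cite{Y}, \cite[Ch.~8]{MB}.

\begin{theorem}\label{yud}
For each $w_0\in L^1\cap L^\infty(\mathbb R^2)$, equation \eqref{euler} has exactly one global weak solution bounded in $L^1\cap L^\infty$. It is transported by the measure preserving flow of its velocity.
\end{theorem}

To describe flows with a few intense vortices, Marchioro and Pulvirenti \cite{MP91} coupled \eqref{euler} with point vortices of strengths $a_1,\dots,a_N\ne0$.

\begin{definition}\label{vw}
Let $\omega_0\in L^1\cap L^\infty(\mathbb R^2)$. A solution of the Vortex-Wave equation on $[0,T]$ consists of $C^1$ paths $\bar z_1,\dots,\bar z_N$ which never collide, and of measure preserving homeomorphisms $\bar X(t,\cdot):\mathbb R^2\setminus\{\bar z_j(0)\}\to\mathbb R^2\setminus\{\bar z_j(t)\}$, of class $C^1$ in $t$, such that $\bar X(0,\alpha)=\alpha$ and
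\[
\partial_t\bar X=\bar u(t,\bar X)+\sum_ja_jK(\bar X-\bar z_j),\qquad
\frac{d\bar z_j}{dt}=\bar u(t,\bar z_j)+\sum_{k\ne j}a_kK(\bar z_j-\bar z_k).
\]
Here $\bar u=K*\bar\omega$ and $\bar\omega(t,\bar X(t,\alpha))=\omega_0(\alpha)$. The total vorticity $\bar w(t)$ is the sum of $\bar\omega(t)$ and the point masses $a_j$ at $\bar z_j(t)$.
\end{definition}

Solutions exist for all time when the strengths have one sign \cite{MP91}. That paper also asked whether Euler flows in which the point vortices are replaced by concentrated blobs converge to such a solution.

For $\omega_0=0$ the question is well understood \cite{MP83,MP93,CS}, and \cite{MP93} also treats an ambient vorticity under localization assumptions. For general $\omega_0$ the closest result is that of Bjorland \cite{B}. He takes $N=1$ and a blob which is a vortex patch of area $\epsilon^2$ and second moment $O(\epsilon^2)$. He proves by compactness that a subsequence converges to a weak solution in primitive variables, the test functions being supported away from the vortex.

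A rate of convergence requires a stability estimate, and these have been available only when $\omega_0$ is flat at the vortices. Starovoitov \cite{St} and Lacave and Miot \cite{LM} prove uniqueness when $\omega_0$ is constant near the vortex. Meyer \cite{Me} recently did so when $\omega_0$ approaches a constant there at an order greater than two. Rates are known for the related inviscid limit when $\omega_0$ is smooth and vanishes near the vortex \cite{NN,N}.

Here we answer the question of \cite{MP91}, with a rate, for every $\omega_0\in L^1\cap L^\infty$ and every $N$. Let $w^\epsilon$ be the solution given by Theorem \ref{yud} with initial data
\[
w_0^\epsilon=\omega_0+\sum_ja_j\rho^\epsilon_{j,0},
\]
and let $X^\epsilon$ be its flow. Denote by $\omega^\epsilon$ and $\rho_j^\epsilon$ the transports of $\omega_0$ and $\rho^\epsilon_{j,0}$ by $X^\epsilon$, and put $u^\epsilon=K*\omega^\epsilon$ and $\delta^\epsilon=\sum_ja_j\rho_j^\epsilon$.

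\medskip\noindent{\bf Assumption A:} Each $\rho^\epsilon_{j,0}$ is a bounded probability density, and
\[
\int\min\big(1,|x-\bar z_j(0)|^2\big)\rho_{j,0}^\epsilon(x)\,dx\le\epsilon^2 .
\]

This only names the scale of the blobs: any bounded probability densities tending weakly to the Dirac masses satisfy it with some $\epsilon\to0$. The second assumption, which is of the kind used in \cite{MP93}, keeps blobs of opposite signs apart.

\medskip\noindent{\bf Assumption B:} If the $a_j$ do not all have the same sign, then the support of $\rho^\epsilon_{j,0}$ shrinks to $\bar z_j(0)$ as $\epsilon\to0$, and $\|\rho^\epsilon_{j,0}\|_\infty\le\epsilon^{-k_0}$ for some fixed $k_0$.

\medskip
We write $\|w\|_{BL}=\sup\{\int\phi\,dw:\ |\phi|\le1,\ \operatorname{Lip}\phi\le1\}$.

\begin{theorem}\label{main}
Let $\omega_0\in L^1\cap L^\infty(\mathbb R^2)$, let $(\bar X,\bar z)$ be a solution of the Vortex-Wave equation on $[0,T]$, and let Assumptions A and B hold. Then for all sufficiently small $\epsilon$ and all $t\in[0,T]$,
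\begin{equation}\label{rate}
\|w^\epsilon-\bar w\|_{BL}+\int|X^\epsilon-\bar X|\,|\omega_0|\,d\alpha+\|u^\epsilon-\bar u\|_{L^\infty}^3
\le C|\log\epsilon|^5\,\epsilon^{\exp(-Ct)} .
\end{equation}
The constant depends only on $T$, $\|\omega_0\|_{L^1\cap L^\infty}$, the strengths and initial positions of the vortices, and their least mutual distance on $[0,T]$. Moreover $\omega^\epsilon\to\bar\omega$ in $C([0,T];L^q(\mathbb R^2))$ for $1\le q<\infty$.

If $\|\rho^\epsilon_{j,0}\|_\infty=O(\epsilon^{-2})$ for all $j$, then also $\|w^\epsilon(t)-\bar w(t)\|_{BL}\ge c\epsilon$ for all $t\in[0,T]$.
\end{theorem}

The data of \cite{B} satisfy our assumptions after $\epsilon$ is renamed. For each fixed $t>0$ the logarithm in \eqref{rate} can be absorbed by increasing $C$. What remains is the modulus in the classical stability estimates for bounded vorticity \cite{Y,L}. We do not decide whether the decay of the exponent in time is necessary in these norms, nor whether Assumption B can be weakened. Since the theorem applies to every solution in the sense of Definition \ref{vw}, it shows in passing that the data determine that solution.

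The difficulty is that at distance $r$ from a vortex the fluid turns with angular velocity of order $r^{-2}$, so a small radial error quickly becomes a large angular one. We therefore weight radial errors by an extra factor $r^{-2}$. This weight appears in \cite{Me}, as does the suggestion that the rapid rotation should produce further cancellations.

The proof has three ingredients. First, we compare both flows with a smooth system, regularized at a scale $\eta$, by the Alekseev--Gr\"obner formula \cite[I.14]{HNW}. Only the linearization of the smooth system then has to be estimated. Second, we show that this linearization grows no faster than $\eta^{-Ct}$, up to logarithms. When two particles at nearly equal radii pass each other, the radial impulses they exchange almost cancel. What is left is a Hilbert transform in time, evaluated at the moment of passing, and it can be summed over all encounters. Third, one step of classical averaging removes the non-resonant action of the fluid within distance $\eta^{1/3}$ of a vortex. This is what yields the initial exponent $1$.

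Section \ref{s:model} constructs the smooth system and Section \ref{s:mom} treats the blobs. Sections \ref{s:tech} and \ref{s:lin} contain the linear estimate, and Section \ref{s:proof} proves Theorem \ref{main}.

\section{Construction of the Comparison System}\label{s:model}

\subsection{Conventions}

After a dilation of the plane, which multiplies $a_j$ and $\epsilon$ by constants, we may assume $|\bar z_j-\bar z_k|\ge20$ on $[0,T]$ for $j\neq k$. Constants in $\ls$, $\approx$ and $O(\cdot)$ do not depend on $\epsilon$ or on the small parameter $\eta$ below. We identify $\mathbb R^2$ with $\mathbb C$, so that $x^\perp=ix$. We fix $p=3/2$, $p'=3$, and a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Labels $\alpha$ within distance $\epsilon^2$ of some $\bar z_j(0)$ are set aside until the last step of the proof. Let $\Sigma$ be the set of the other labels, and let $d\nu=|\omega_0|\,d\alpha$ on $\Sigma$. A prime on a quantity attached to a label, as in $X'$ or $\omega_0'$, means evaluation at a second label $\alpha'$.

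A \emph{state} is a pair $(X,z)$ with $X-\mathrm{id}\in L^\infty(\Sigma)$ and $z\in\mathbb C^N$. It is \emph{admissible} if $|z_j-z_k|\ge10$ for $j\ne k$ and the image measure $X_\#\nu$ has density at most $2\|\omega_0\|_\infty$. To a state we attach
\[
r(\alpha)=\min\big(2,\min_j|X(\alpha)-z_j|\big),\qquad d\mu=r^{-2}d\nu .
\]
For an admissible state each zone $\{\varrho/2<r\le\varrho\}$ has $\mu$-measure $O(1)$.

\subsection{The Regularized System}

Let $\eta$ be small, and put
\[
\lambda=\log(1/\eta),\qquad \ell=\eta^{1/3}.
\]
Let $G_\eta$ be the convolution of $G$ with a standard radial mollifier supported in the ball of radius $\eta$, so that $G_\eta=G$ outside this ball. Let $K_\eta=\nabla^\perp G_\eta$. For $Z,Z'\in\mathbb C$ put $q=Z'/Z$ and
\[
\beta_0=1-\chi\big(|Z'|/(2\eta)\big),\qquad\beta_1=\beta_0\,\chi(|Z'|/\ell),\qquad\beta_2=\chi(4|q|).
\]
Define
\begin{align*}
R(Z,Z')&=\tfrac1{2\pi}\re\big[\beta_2\log(1-q)-(1-\beta_2)/q\big],\\
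\Gamma_0(Z,Z')&=\beta_0G_\eta(Z-Z')+(1-\beta_0)G_\eta(Z)-\beta_1R(Z,Z').
\end{align*}
Set $\Gamma(x,x';z)=\Gamma_0(x-z_j,x'-z_j)$, where $z_j$ is the vortex nearest to $x'$. This is a smooth function, because it equals $G_\eta(x-x')$ when $|x'-z_j|\ge2\ell$.

For $|q|\le1/4$ we have $R=G(Z-Z')-G(Z)$, and for $|q|\ge1/2$ we have $R=Z\cdot\nabla G(-Z')$. It follows that
\begin{gather}
\Gamma_0=G_\eta(Z)\quad\text{if }|Z'|\le2\eta\text{ or }|Z'|\le\min(\ell,|Z|/4),\label{G1}\\
\nabla_Z^\perp\Gamma_0(0,Z')=\big(1-\chi(|Z'|/\ell)\big)K(-Z').\label{G2}
\end{gather}
Thus fluid within distance $\ell$ of a vortex acts on more distant fluid as though it were located at the vortex. We also have
\begin{equation}\label{G3}
|\nabla_{x',z}^l\nabla_x^k\Gamma|\ls(|x-x'|+\eta)^{-k-l},\qquad k\ge1,\quad l=0,1 .
\end{equation}
Indeed $|\nabla_{Z'}^l\nabla_Z^kR|\ls|Z'|^{1-l}(|Z|+|Z'|)^{-k-1}$, and by \eqref{G1} the derivative of $\beta_0$ contributes only when $|Z|\ls\eta$.

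The \emph{regularized system} moves every particle $X(\alpha)$ and every vortex $z_j$ by the divergence free field
\begin{equation}\label{model}
U(x)+\sum_ka_kK_{\eta^4}(x-z_k),\qquad U(x)=\int_\Sigma\nabla_x^\perp\Gamma(x,X';z)\,\omega_0'\,d\alpha'.
\end{equation}
It is a smooth ordinary differential equation $\dot{\mathbf x}=\mathcal V(\mathbf x)$ for the state $\mathbf x=(X,z)$. A solution with admissible initial state exists and is admissible for as long as $|z_j-z_k|\ge10$. By \eqref{G3}, admissible states satisfy
\begin{equation}\label{U}
|U|\ls1,\qquad|\nabla U|\ls\lambda .
\end{equation}
With $m=r^3/(r^3+\eta)$, we measure a variation $(\xi,\zeta)$ of the state $(X,z)$ by the seminorms
\[
\|(\xi,\zeta)\|_{\rm in}=|\zeta|+\|m\,\xi\,1_{r\ge\eta^2}\|_{L^p(\mu)},\qquad
\|(\xi,\zeta)\|_{\rm out}=|\zeta|+\|r^2\xi\,1_{r\ge\ell}\|_{L^p(\mu)} .
\]

\subsection{Approximate Solutions and the Corrector}

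\begin{definition}\label{approx}
An approximate solution with error $\hat\epsilon=\hat\epsilon(t)$ is a $C^1$ curve of states $(\tilde X,\tilde z)$, with $|\tilde z_j-\tilde z_k|\ge19$ and $\tilde X_\#\nu\le\|\omega_0\|_\infty dx$, such that
\[
\partial_t\tilde X=\tilde u(\tilde X)+\sum_ja_jK(\tilde X-\tilde z_j)+f,\qquad
\frac{d\tilde z_j}{dt}=\tilde u(\tilde z_j)+\sum_{k\ne j}a_kK(\tilde z_j-\tilde z_k)+g_j .
\]
Here $\tilde u(x)=\int_\Sigma K(x-\tilde X')\omega_0'\,d\alpha'$, and for all $0<\varrho\le2$ we require
\[
|g_j|\ls\hat\epsilon\log(1/\hat\epsilon),\qquad\|f\,1_{\varrho/2<r\le\varrho}\|_{L^p(\mu)}\ls\hat\epsilon^2\varrho^{-3}.
\]
\end{definition}

The velocity removed through $R$ can be as large as $\ell$. However it oscillates rapidly, and a change of variables of size $\eta$ accounts for it.

\begin{lemma}\label{corr}
Given an approximate solution with error $\hat\epsilon\ge\eta$, there is a field $Y(t,x)$ with $|Y|\ls\eta$ and $|\nabla Y|\ls\ell^2$ such that $\mathbf x=(\tilde X+Y(\tilde X),\tilde z+Y(\tilde z))$ is a $C^1$ curve of admissible states and
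\[
\|\dot{\mathbf x}-\mathcal V(\mathbf x)\|_{\rm in}\ls\lambda^2\hat\epsilon^2/\eta .
\]
\end{lemma}

\begin{proof}
With $\Li q=\sum_{n\geq1} q^n/n^2$, let $y=\nabla_Z^\perp(\Phi_0+\Phi_1)$, where
\[
\Phi_0=-|Z'|^2\im\frac1q,\qquad\Phi_1=\frac{\beta_2|Z'|^2}{1-|q|^2}\im\Big[\frac1q+\Li q\Big].
\]
We have $\nabla_Z^\perp\Phi_0=Z'$, and $\Phi_1=0$ for $|q|\ge1/2$. For $|q|\le1/4$,
\[
\Phi_0+\Phi_1=|Z'|^2(1-|q|^2)^{-1}\im(\Li q-q).
\]
Hence $|y|\ls|Z'|$, $|\nabla_{Z'}y|\ls1$ and $|\nabla_Zy|\ls|q|^41_{|q|\le1/2}$.

Write $R=R_0+R_1$, where $R_0=-\frac1{2\pi}\re(1/q)$ and $R_1=\frac{\beta_2}{2\pi}\re[\log(1-q)+1/q]$. Let $\mathcal L=K(Z)\cdot\nabla_Z+K(Z')\cdot\nabla_{Z'}$. This operator annihilates $|Z|$ and $|Z'|$, and $\mathcal Lq=iq(1-|q|^2)/(2\pi|Z'|^2)$. Therefore $\mathcal L\Phi_1=-R_1$. Also $\mathcal LZ'=-\nabla_Z^\perp R_0$. Since $K$ is divergence free, $\mathcal L\nabla_Z^\perp\Phi_1=\nabla_Z^\perp\mathcal L\Phi_1+\nabla_Z^\perp\Phi_1\cdot\nabla K(Z)$. Together these give
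\begin{equation}\label{hom}
\mathcal Ly=-\nabla_Z^\perp R+\big(y(Z,Z')-y(0,Z')\big)\cdot\nabla K(Z).
\end{equation}
Define $Y=\sum_jY_j$ by
\[
Y_j(x)=\frac1{a_j}\int(\beta_1y)(x-\tilde z_j,\tilde X'-\tilde z_j)\,\omega_0'\,d\alpha' .
\]
Then $|Y_j|\ls\ell^3=\eta$ and $|\nabla Y_j(\tilde z_j+Z)|\ls\min(|Z|^2,\eta^2|Z|^{-4})$. Hence $\mathrm{id}+\sigma Y$, for $0\le\sigma\le1$, takes $(\tilde X,\tilde z)$ to an admissible state and changes $r$ by a factor close to $1$.

Put $E=\lambda\hat\epsilon^2/\eta$, so that $\lambda\eta+|g|\ls E$. Fix a label with $r\ge\eta^2/2$, and let $Z_j=\tilde X-\tilde z_j$ and $y_j=Y_j(\tilde X)-Y_j(\tilde z_j)$. The log-Lipschitz bound gives
\[
|\dot Z_j-a_jK(Z_j)|\ls|f|+|g|+\begin{cases}\lambda r&\text{if }|Z_j|\le2,\\ 1/r&\text{otherwise.}\end{cases}
\]
The product of this quantity with $|\nabla Y_j(\tilde X)|$ is $O(E+|f|)$. Its $\nu$-integral over $\{2\eta\le|Z_j|\le2\ell\}$ is $O(E)$, since the zone $r\approx\varrho$ contributes $O(\hat\epsilon^2/\varrho)$ to $\int|f|\,d\nu$. So \eqref{hom} implies
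\[
\frac d{dt}Y_j(\tilde X)=-\int\beta_1\nabla_Z^\perp R\,\omega_0'\,d\alpha'+a_j\,y_j\cdot\nabla K(Z_j)+O(E+|f|).
\]
Add the integral terms, summed over $j$, to $\tilde u(\tilde X)$. The result is the value at $\tilde X$ of the field $U$ of the state $(\tilde X,\tilde z)$, up to an error $O(\eta)$ caused by the mollification and by $\beta_0$. By \eqref{G3}, passing from $(\tilde X,\tilde z)$ to $\mathbf x=(X,z)$ along $\mathrm{id}+\sigma Y$ changes this value by $O(\lambda\eta)$.

Next, $X-z_j=Z_j+y_j+y_j^*$ with $|y_j|\ls\min(|Z_j|^3,\eta)$. The contribution $y_j^*$ of the $Y_k$ with $k\ne j$ is $O(\eta^2|Z_j|)$ if $|Z_j|\le2$, and $O(\eta)$ otherwise. Thus
\[
K(X-z_j)=K(Z_j)+y_j\cdot\nabla K(Z_j)+O(\eta+\eta^2/r).
\]
The particle component of $\dot{\mathbf x}-\mathcal V(\mathbf x)$ is therefore $O(E+|f|+\eta^2/r)$. The same computation shows that the vortex components are $O(E)$; for $Y_j(\tilde z_j)$ one uses $\mathcal LZ'=-\nabla_Z^\perp R_0$ in place of \eqref{hom}. Since $m\le\min(1,r^3/\eta)$, each of the $O(\lambda)$ dyadic zones contributes $O(E)$ to the seminorm.
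\end{proof}

\section{Estimates for the Moments of the Blobs}\label{s:mom}

We localize the moment method of \cite{MP83,B} by the symmetrization of Delort and Schochet \cite{D,Sc}. Let $\chi_j=\chi(|x-\bar z_j(t)|)$, and let $B_j$ be the unit ball around $\bar z_j(t)$. Define
\begin{gather*}
A_j=\int\chi_j\delta^\epsilon,\qquad M_j=\frac1{A_j}\int x\chi_j\delta^\epsilon,\\
I_\epsilon=\int\Psi|\delta^\epsilon|,\qquad\Psi=\sum_j\chi_j|x-M_j|^2+1-\sum_j\chi_j .
\end{gather*}
At $t=0$, Assumption A gives $I_\epsilon+|A_j-a_j|+|M_j-\bar z_j|^2\ls\epsilon^2$.

Let $T_\epsilon\le T$ be the largest time up to which $|M_j-\bar z_j|\le1/4$, $|A_j-a_j|\le|a_j|/2$ and, if the signs are mixed, each $\rho_j^\epsilon$ is supported in $\{|x-M_j|\le1/2\}$.

\begin{lemma}\label{mom}
There is a constant $C_0$ such that, with $\epsilon_t=\epsilon^{\exp(-C_0t)}$ and $\epsilon$ small, the following hold on $[0,T_\epsilon]$.
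\begin{itemize}
\item[(i)] $I_\epsilon+|A_j-a_j|\ls\epsilon_t^2$.
\item[(ii)] If the signs are mixed, $\rho_j^\epsilon$ is supported in $\{|x-M_j|\le3/8\}$.
\item[(iii)] $(X^\epsilon,M)$ and $(\bar X,\bar z)$ are approximate solutions with error $\epsilon_t$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For a test function $\phi$ let $H_\phi(x,x')=(\nabla\phi(x)-\nabla\phi(x'))\cdot K(x-x')$. Then $|H_\phi|\ls\|\nabla^2\phi\|_\infty$ and
\[
\frac d{dt}\int\phi\,\delta^\epsilon=\int(\partial_t\phi+u^\epsilon\cdot\nabla\phi)\delta^\epsilon+\frac12\iint H_\phi\,\delta^\epsilon(x)\delta^\epsilon(x').
\]
Suppose that on each $B_j$ the Hessian of $\phi$ is a constant multiple of the identity. Then $H_\phi=0$ on $B_j\times B_j$. The mass of $|\delta^\epsilon|$ outside $\bigcup B_j$ is $O(I_\epsilon)$, so
\[
\frac d{dt}\int\phi\,\delta^\epsilon=\sum_j\int_{B_j}(\partial_t\phi+F_j\cdot\nabla\phi)\delta^\epsilon+O(I_\epsilon),\qquad F_j=u^\epsilon+\sum_{k\ne j}K*(1_{B_k}\delta^\epsilon).
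\]
The field $F_j$ is bounded and log-Lipschitz on $B_j$. Taking $\phi=\chi_j$ and $\phi=x\chi_j$, and using Jensen's inequality, we find
\begin{equation}\label{Mdot}
|\dot A_j|\ls I_\epsilon,\qquad|\dot M_j-F_j(M_j)|\ls I_\epsilon^{1/2}\log(2+1/I_\epsilon).
\end{equation}
Now take $\phi=\pm\Psi$ if the signs agree, and $\phi=\sum\operatorname{sgn}(a_j)\chi_j|x-M_j|^2$ otherwise. Since $\int_{B_j}(x-M_j)\delta^\epsilon=O(I_\epsilon)$, we get
\[
\dot I_\epsilon=2\sum_j\int_{B_j}(x-M_j)\cdot(F_j(x)-F_j(M_j))|\delta^\epsilon|+O(I_\epsilon)\ls I_\epsilon\log(2+1/I_\epsilon).
\]
Integration gives (i).

(ii) We use the iteration of \cite{MP93,ISG}. The blob $\rho_j^\epsilon$ is transported by $F_j+a_jK*\rho_j^\epsilon$. Let $\varrho(t)$ solve $\dot\varrho=C\varrho\log(1/\varrho)$ with $\varrho(T)=1/8$. By \eqref{Mdot} we can choose $C$ so that, for small $\epsilon$, $|F_j(x)-\dot M_j|\le\dot\varrho$ whenever $|x-M_j|\le3\varrho$.

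Fix $n$. For $0\le l<n$ let $\phi_l$ be a smooth nondecreasing function of $|x-M_j|/\varrho$ which rises from $0$ to $1$ on $[1+l/n,1+(l+1)/n]$, and let $\phi_{-1}=1$. Then $\partial_t\phi_l+F_j\cdot\nabla\phi_l\le0$. The kernel $H_{\phi_l}$ vanishes unless one of its arguments, say $x$, lies in the support of $\nabla\phi_l$. In that case $\phi_{l-1}(x)=1$ and $|H_{\phi_l}|\le C_n|x'-M_j|$, because $H_{\phi_l}(x,M_j)=0$. Hence
\[
\frac d{dt}\int\phi_l\rho_j^\epsilon\le C_n\epsilon_T\int\phi_{l-1}\rho_j^\epsilon .
\]
By Assumption B, $\int\phi_l\rho_j^\epsilon=0$ initially for $l\geq0$. So the mass outside radius $2\varrho$ is at most $C_n\epsilon_T^n$, which is less than $\epsilon^{k_0+1}$ if $n$ is large and $\epsilon$ is small.

This mass induces a velocity $O(\epsilon^{1/2})$, by the inequality $\|K*\rho\|_\infty^2\ls\|\rho\|_1\|\rho\|_\infty$. On the circle $|x-M_j|=3\varrho$ the rest of the blob induces a radial velocity $O(\epsilon_T)$. The circle expands with speed $3\dot\varrho$, so no particle of the blob reaches it.

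(iii) The labels outside $\Sigma$ have measure $O(\epsilon^4)$ and induce a velocity $O(\epsilon^2)$. Under $\bar X$ the labels in $\Sigma$ keep a positive distance from the vortices, since $|\dot r|\ls r\log(4/r)$. On the regions visited by these labels both velocity fields are bounded and uniformly continuous, so both curves are $C^1$. This settles the case of $(\bar X,\bar z)$.

For $(X^\epsilon,M)$ the bound on $g_j$ follows from \eqref{Mdot} and (i). Up to $O(\epsilon^2)$, the error $f$ is the value at $x=X^\epsilon$ of
\begin{multline*}
\sum_j\int\big[K(x-x')-K(x-M_j)+(x'-M_j)\cdot\nabla K(x-M_j)\big](\chi_j\delta^\epsilon)(x')\,dx'\\
+\sum_j(A_j-a_j)K(x-M_j)+K*\Big(\big(1-\sum_j\chi_j\big)\delta^\epsilon\Big)(x).
\end{multline*}
Since $p<2$, any translate of $K$ has $L^p(\mu)$ norm $O(1/\varrho)$ on the zone $\{\varrho/2<r\le\varrho\}$. So the second line has norm $O(\epsilon_t^2/\varrho)$. The bracket has norm $O(|x'-M_j|^2\varrho^{-3})$: use Taylor's formula if $|x'-M_j|\le\varrho/4$, and bound the three terms separately otherwise. Minkowski's inequality and (i) finish the proof.
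\end{proof}

\section{Technical Averaging Lemmas}\label{s:tech}

In this section and the next, $(X,z)$ is an admissible solution of the regularized system on an interval $[t_-,t_+]$ of length at most $t_*$. A \emph{trajectory} is any integral curve of the field \eqref{model}. By \eqref{U}, $|\dot r|\ls\min(1,\lambda r)$ along trajectories. We fix $t_*$, independently of $\eta$, so small that $r$ changes by at most $1/2$ and by at most a factor $\eta^{-1}$. A label is \emph{inner} for the vortex $z_j$ if $|X-z_j|\le1$ at time $t_-$. It is \emph{outer} if it is inner for no vortex.

For a time interval $I\subset[t_-,t_+]$, let $F_I$ be the mean of $F$ on $I$, let $|F|_p=(|I|^{-1}\int_I|F|^p)^{1/p}$, and let $\Delta(t)=\operatorname{dist}(t,\partial I)$. The maximal Hilbert transform is
\[
H^*F(t_0)=\sup_{a>0}\Big|\int_{I\cap\{|t-t_0|>a\}}\frac{F(t)}{t-t_0}\,dt\Big|.
\]
We use three classical facts, valid for every exponent in $(1,\infty)$; see \cite{S}. They are the bound $|H^*F|_p\ls|F|_p$, Hardy's inequality $|(F-F(t_0))/(t-t_0)|_p\ls|\dot F|_p$, and the John--Nirenberg inequality $|F-F_I|_p\ls\|F\|_{BMO(I)}$. A \emph{test function} is a Lipschitz function $\varphi$ on $I$ which vanishes at both ends. For these, Hardy's inequality gives $|\varphi/\Delta|_p\ls|\dot\varphi|_p$.

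If $|I|\le1/\lambda$, then $r$ varies on $I$ by a bounded factor. In estimates on such an interval, $r$ and $\mu$ may be evaluated at any fixed time of $I$.

\subsection{The Motion Around One Vortex}

Fix $j$. For a trajectory $x(t)$ with $\eta^3\le r\le2$, write $Z=x-z_j=e^{s+i\theta}$, so that $r=e^s$, and put $\Omega=a_j/(2\pi r^2)$. Then
\begin{equation}\label{polar}
\dot s=-r^{-2}\psi_\theta,\qquad\dot\theta=\Omega+r^{-2}\psi_s .
\end{equation}
Here $\psi$ is the stream function of $U+\sum_{k\ne j}a_kK(\cdot-z_k)$ minus its first order Taylor polynomial at $z_j$. By \eqref{U}, the first and second derivatives of $\psi$ in $(s,\theta)$ are $O(\lambda r^2)$.

With $\vt=\theta-\theta'$ we split
\begin{gather*}
\psi=\int\cG(s,s',\vt)\,\omega_0'\,d\alpha'+\psi^{\rm rem},\\
\cG=\Gamma_0(Z,Z')-\Gamma_0(0,Z')-Z\cdot\nabla_Z\Gamma_0(0,Z').
\end{gather*}
The integral is over the inner labels of $z_j$, as are all label integrals in this section. The \emph{remote} part $\psi^{\rm rem}$ comes from the other labels and the other vortices.

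Let $\chi_0$ be smooth and even, supported in $[-4,4]$, with $\sum_n\chi_0(\vt+2\pi n)=1$. Define near and far kernels by
\[
\cG^\circ=\cG-\cG|_{\vt=\pi},\qquad\cG^n=\chi(|s-s'|)\cG^\circ,\qquad\cG^f=\cG^\circ-\cG^n,\qquad\cH=\chi_0(\vt)\cG^n .
\]
Let $\psi^n$ be the part of $\psi$ with kernel $\cG^n$. Put
\[
h=|s-s'|+\eta/r,\qquad d=|\vt|+h .
\]
Finally let $\mathcal B=0$ in the cases listed in \eqref{G1}. In the other cases let $\mathcal B=(r/r')^2$ if $r<r'$, and $\mathcal B=r/r'$ if $r\ge r'$.

\begin{lemma}\label{kern}
The functions $\cG^\circ$ and $\partial_s\partial_{s'}\cG$ vanish for $r'\le2\eta$. For $|s-s'|\ge1$, they and their derivatives are $O(\mathcal B)$. For $|s-s'|\le2$, $|\vt|\le4$ and $r'\ge2\eta$, the derivatives of order $k\ge1$ of $\cG$, $\cG^n$ and $\cH$ are $O(d^{-k})$. Moreover $\cH$ is even in $\vt$, and
\begin{gather}
|(\partial_s+\partial_{s'})\partial_\vt^2\cH|\ls d^{-2},\qquad|\partial_s\partial_\vt^2\cH|\ls d^{-2}+hd^{-4},\label{H1}\\
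|\partial_\vt(\vt\,\partial_\vt\cH)|\ls1+hd^{-2}.\label{H2}
\end{gather}
\end{lemma}

\begin{proof}
With $R_1$ as in the proof of Lemma \ref{corr},
\[
\cG=\beta_0\big[G_\eta(Z-Z')-G(Z')+\tfrac1{2\pi}\re\tfrac1q\big]+(1-\beta_0)[G_\eta(Z)-G_\eta(0)]-\beta_1R_1 .
\]
Let $r'\ge2\eta$. The first bracket equals $\frac1{2\pi}\re[\log(1-1/q)+1/q]$ if $s'\ge s+1$, and $\frac1{2\pi}(s-s'+\re[\log(1-q)+1/q])$ if $s'\le s-1$. Together with \eqref{G1}, this gives the bounds by $\mathcal B$.

For $|s-s'|\le2$, the only term with unbounded derivatives is $G_\eta(Z-Z')$. It is a function of
\[
|Z-Z'|^2=2e^{s+s'}(\cosh(s-s')-\cos\vt)
\]
whose $k$th derivative is $O((rd)^{-2k})$. This gives the bounds $d^{-k}$. The operator $\partial_s+\partial_{s'}$ multiplies $|Z-Z'|^2$ by $2$, while $(\partial_s-\partial_{s'})|Z-Z'|^2$ is $O(r^2h)$ and does not depend on $\vt$. This gives \eqref{H1}.

The bound \eqref{H2} follows from the bounds $d^{-k}$ if $|\vt|\le Ch$ or $|\vt|\ge1$. In the remaining range $G_\eta=G$, and
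\[
4\pi\vt\,\partial_\vt G(Z-Z')=\frac{\vt\sin\vt}{\cosh(s-s')-\cos\vt}
\]
has $\vt$-derivative $O(1+h^2|\vt|^{-3})$.
\end{proof}

Particles at different scales turn at different speeds. If $F(s,s',\vt)$ is supported in $|s-s'|\ge1$, then along two trajectories \eqref{polar} gives
\begin{equation}\label{ibp}
\partial_\vt F=\frac d{dt}\frac F{\Omega-\Omega'}+O\big(\lambda\min(r,r')^2(|F|+|\nabla F|)\big),
\end{equation}
and $|\Omega-\Omega'|^{-1}\ls\min(r,r')^2$ on the support of $F$.

\begin{lemma}\label{far}
Along a trajectory with $\eta^3\le r\le1/4$ we have, for $k=1,2$,
\[
\partial_\theta^k(\psi-\psi^n)=\dot B_k+O(\lambda^2r^4),\qquad|B_k|\ls\lambda r^4 .
\]
Consequently
\begin{equation}\label{drift}
|s(t)-s(t_0)|\ls|t-t_0|+\lambda r^2\qquad\text{for }|t-t_0|\le1/\lambda .
\end{equation}
\end{lemma}

\begin{proof}
For the kernel $\cG^f$ use \eqref{ibp} and $\int\mathcal B\min(r,r')^2d\nu'\ls\lambda r^4$.

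Remote labels stay at distance at least $1/2$ from $z_j$, and $\int_\Sigma|\dot X|\,d\nu+|\dot z|\ls1$. So by \eqref{G3}, $\psi^{\rm rem}$, $\partial_t\psi^{\rm rem}$ and their derivatives in $(s,\theta)$ are $O(r^2)$. Hence $\partial_\theta^k\psi^{\rm rem}=\frac d{dt}(\Omega^{-1}\partial_\theta^{k-1}\psi^{\rm rem})+O(\lambda r^4)$.

For \eqref{drift}, integrate $\frac d{dt}(r^2/2)=-\psi_\theta$ and use $|\psi^n_\theta|\ls r^2\iint d^{-1}ds'd\vt\ls r^2$.
\end{proof}

\subsection{Encounters Between Two Particles}

Along a trajectory let $b(t)$ be a primitive of $\psi_{\theta\theta}$. For $\tau\le1/\lambda$ define
\[
\Lambda(\tau)=\sup\ (\max_Ir)^{-4}\,|b-b_I|_2 .
\]
The supremum is over intervals $I$ with $|I|\le\tau$ and over trajectories with $\eta^3\le r\le2$ on $I$. It is finite, and we shall show by a bootstrap that it is $O(\lambda)$. In the next three lemmas we assume
\begin{equation}\label{boot}
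L|I|\le c_0,\qquad L=\Lambda(|I|)+\lambda ,
\end{equation}
where $c_0$ is a small constant. In particular $s$ varies by at most $1/2$ on $I$.

A \emph{lift} of two trajectories $Z,Z'$ is a continuous determination $\vt(t)$ of $\theta-\theta'$ on $I$. We say that it \emph{crosses at $t_0\in I$ with speed $V$} if at time $t_0$
\[
\vt=0,\qquad|s-s'|\le5,\qquad\eta^2\le r,r'\le(c_0/\lambda)^{1/2},\qquad V=\Omega-\Omega' .
\]

\begin{lemma}\label{twist}
Suppose that a lift crosses with speed $V$, and translate time so that $t_0=0$. There is a function $\mathfrak b$ with $\|\mathfrak b\|_{BMO(I)}\ls L$ such that, on $I$,
\begin{gather*}
\vt(t)=V\big[t+e(t)+O\big(|t|(L^2t^2+|t|+\lambda r^2)\big)\big],\\
e(t)=\int_0^t(2\sigma-t)\mathfrak b(\sigma)\,d\sigma .
\end{gather*}
In particular $|e(t)|\ls Lt^2$ and $|\vt(t)-Vt|\le|Vt|/10$.
\end{lemma}

\begin{proof}
With $J=r^2/2$, system \eqref{polar} reads $\dot\theta=\Omega+\psi_J$, $\dot J=-\psi_\theta$. Consider the trajectories which start at time $0$ on the radial segment from $Z'$ to $Z$, parametrized by the initial value of $\Omega$. Let $\Theta$ and $P/\Omega_J(0)$ be the derivatives of $\theta$ and $J$ with respect to this parameter. Here $\Omega_J(0)$ is the initial value of $d\Omega/dJ=-a_j/(\pi r^4)$. Then $\Theta(0)=0$, $P(0)=1$ and
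\[
\dot\Theta=\gamma\Theta+(1+n)P,\qquad\dot P=\dot\beta\,\Theta-\gamma P ,
\]
where
\[
\gamma=\psi_{J\theta},\qquad \beta=-\Omega_J(0)\,b,\qquad 1+n=(\Omega_J+\psi_{JJ})/\Omega_J(0).
\]
We have $|\gamma|\ls\lambda$ and, by \eqref{drift}, $|n(t)|\ls\bar n:=|t|+\lambda r^2\ls c_0$.

Fix $t$, say $t>0$, and add a constant to $\beta$ so that it has mean zero on $[0,t]$. Then $\int_0^t\beta^2\ls L^2t$. For $\tilde P=P-\beta\Theta$ we find
\begin{align*}
\dot\Theta&=(\gamma+\beta)\Theta+\tilde P+n(\tilde P+\beta\Theta),\\
\dot{\tilde P}&=-(\gamma+\beta)\tilde P-(2\gamma\beta+\beta^2)\Theta-n\beta(\tilde P+\beta\Theta).
\end{align*}
For small $c_0$, a continuity argument gives $|\tilde P|\le2$ and $|\Theta|\le3t$ on $[0,t]$. Substituting back, we get for $0\le\sigma\le t$
\[
\tilde P(\sigma)=1-\int_0^\sigma(\gamma+\beta)+O(L^2t^2+\bar n),\qquad\Theta(\sigma)=\sigma+O(Lt^2+\bar nt).
\]
One more substitution yields
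\[
\Theta(t)=t+\int_0^t(2\sigma-t)(\gamma+\beta)\,d\sigma+O(L^2t^3+\bar nt).
\]
The integral is unchanged when a constant is added to $\beta$, so the normalization plays no role in this formula. Integrate over the parameter, and let $\mathfrak b$ be the average of $\gamma+\beta$.
\end{proof}

The next lemma expresses the cancellation within one encounter.

\begin{lemma}\label{cross}
If a lift crosses at $t_0$ with speed $V$, then every test function satisfies
\[
\Big|\int_I\varphi\,\partial_\vt^2\cH(s,s',\vt)\,dt\Big|\ls\frac{H^*\dot\varphi(t_0)+|\dot\varphi|_p}{V^2+\eta^2}.
\]
\end{lemma}

\begin{proof}
Since $|\partial_\vt^2\cH|\ls\eta^{-2}$, we may assume $|V|\ge\eta$. Take $t_0=0$, let $h$ denote its value at time $0$, and put $d_0=|Vt|+h$. Then $d_0\gtrsim|V|(|t|+r^2)$.

By \eqref{polar}, $|\frac d{dt}(s-s')|\ls\lambda(|\vt|+|s-s'|)$. So $s-s'$ changes by $O(\lambda|t|d_0)$ between the times $0$ and $t$, and $d\approx d_0$. Define the odd function
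\[
\kappa(t)=V\,\partial_\vt\cH(s(0),s'(0),Vt).
\]
We first freeze $s$ and $s'$ at time $0$, using \eqref{H1} and \eqref{drift}. We then expand in $\vt$ about $Vt$, using Lemma \ref{twist}. This gives
\[
\partial_\vt^2\cH=V^{-2}(\dot\kappa+\ddot\kappa\,e)+O\big((L^2t^2+|t|+\lambda r^2)d_0^{-2}+\lambda h|t|d_0^{-3}\big).
\]
The integral of the error over $I$ is at most a constant times
\[
V^{-2}\big(L^2|I|+\log(1/r)+\lambda\big)\ls LV^{-2}.
\]
This is acceptable, because $L\|\varphi\|_\infty\ls|\dot\varphi|_p$ by \eqref{boot}.

The function $\mathfrak m(t)=t\kappa(t)$ is even and vanishes at $0$. By \eqref{H2}, $|\dot{\mathfrak m}|$ has a nonincreasing majorant on $(0,\infty)$ with integral $O(1)$. Hence
\[
\Big|\int_I\varphi\dot\kappa\Big|=\Big|\int_0^\infty\dot{\mathfrak m}(a)\int_{I\cap\{|t|>a\}}\frac{\dot\varphi(t)}t\,dt\,da\Big|\ls H^*\dot\varphi(0).
\]

It remains to bound $\int_I\varphi\ddot\kappa e$. We have $|\ddot\kappa e|\ls L/|t|$. Let $T_0=\Delta(0)$, so that $\Delta(t)\le2|t|$ for $|t|\ge T_0$. By Hardy's inequality we may replace $\varphi$ by $\varphi(0)1_{[-T_0,T_0]}$ at the cost $O(L|I||\dot\varphi|_p)$. Fubini's theorem gives
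\[
\int_{-T_0}^{T_0}\ddot\kappa e\,dt=\int_0^{T_0}\big(\mathfrak b(\sigma)-\mathfrak b(-\sigma)\big)\int_\sigma^{T_0}(2\sigma-t)\ddot\kappa(t)\,dt\,d\sigma .
\]
After integration by parts, the inner integral equals $-\dot{\mathfrak m}(\sigma)+O(1/T_0)$. It therefore has a nonincreasing majorant on $[0,T_0]$ with integral $O(1)$. The BMO bound gives $\int_0^a|\mathfrak b(\sigma)-\mathfrak b(-\sigma)|\,d\sigma\ls La$ for all $a\le T_0$. So the last display is $O(L)$, as required.
\end{proof}

\subsection{Summation Over Encounters}

The function $\partial_\vt^2\cG^n$ is the sum of $\partial_\vt^2\cH$ over all lifts. A pair of trajectories contributes only if $|s-s'|\le2$ and $\max(r,r')\ge2\eta$ at some time in $I$. We restrict attention to such pairs; the condition is symmetric.

\begin{lemma}\label{count}
Fix a trajectory $Z$ with $\eta^3\le r\le2$ on $I$. For every function $F\ge0$ on $I$ and every $t\in I$,
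\begin{gather}
\int\sum_{\text{\rm crossing lifts}}\frac{F(t_0)}{V^2+\eta^2}\,d\nu'\ls\lambda r^4\int_IF,\label{c1}\\
\int\sum_{\text{\rm other lifts}}\big(d^{-2}1_{|\vt|\le4,\,|s-s'|\le2}\big)(t)\,d\nu'\ls\frac{\lambda r^4}{\Delta(t)}.\label{c2}
\end{gather}
\end{lemma}

\begin{proof}
The flow preserves $d\theta'dJ'$ on the universal cover. So the map sending $(t_0,J'(t_0))$ to the lifted position of $Z'$ at a fixed time has Jacobian $|\dot\vt(t_0)|$. This is $O(|V|)$ by Lemma \ref{twist}. Since $dJ'\approx r^4dV$, crossing lifts are distributed with density $O(r^4|V|)$ in the variables $(t_0,V)$. As $|V|\ls r^{-2}$, integration in $V$ gives \eqref{c1}.

The left side of \eqref{c2} is always $O(\lambda r^2)$. We may therefore assume $\Delta=\Delta(t)\ge C_1r^2$, with $C_1$ large. Then $\lambda r^2\le c_0/C_1$, so the lifts in \eqref{c2} do not vanish on $I$. Fix the value $\vt_0$ of $\vt(t)$, say $0<\vt_0\le4$. We claim that $s'(t)$ lies in an interval of length $O(r^2\vt_0/\Delta)$.

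Consider the trajectories which cross $Z$ at time $t+\Delta$ with speed in $[-5/\Delta,5/\Delta]$. By Lemma \ref{twist} and continuity, one of them, $Z^+$, has $\theta-\theta^+=\vt_0$ at time $t$. It then has $\theta-\theta^+\le3\vt_0$ at time $t-\Delta$. Note that $Z^+$ does not depend on $Z'$.

The pair $Z^+,Z'$ crosses at time $t$ with some speed $V^+$. Apply Lemma \ref{twist} to this pair. The inequality $\vt(t+\Delta)>0$ gives $V^+>0$, and $\vt(t-\Delta)>0$ gives $0.9\,V^+\Delta\le3\vt_0$. Thus $|s'(t)-s^+(t)|\ls r^2\vt_0/\Delta$, as claimed. The left side of \eqref{c2} is now at most a constant times
\[
r^2\int_0^4\frac{r^2\vt_0/\Delta}{(\vt_0+\eta)^2}\,d\vt_0\ls\frac{\lambda r^4}\Delta.\qedhere
\]
\end{proof}

For a function $F$ of time and label, let $\|F\|_I$ be the $L^p(\mu)$ norm of $|F|_p$. Define $\|F\|_I^*$ in the same way with $p'$ in place of $p$.

\begin{corollary}\label{key}
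There is $\tau_0\approx1/\lambda$ such that the following hold whenever $|I|\le\tau_0$.
\begin{itemize}
\item[(i)] Along every trajectory with $\eta^3\le r\le2$, $|b-b_I|_{p'}\ls\lambda r^4$.
\item[(ii)] For families of test functions $\varphi$ and of Lipschitz functions $D$ on $I$, indexed by the labels,
\[
\iint r^{-2}\Big|\int_I\partial_\vt^2\cG^n\,\varphi D'\,dt\Big|\,d\mu\,d\mu'\ls\lambda|I|\,\|\dot\varphi\|_I^*\big(\|D\|_I+|I|\|\dot D\|_I\big).
\]
\end{itemize}
\end{corollary}

\begin{proof}
(i) Assume \eqref{boot}. If $r\le1/4$ on $I$, then Lemmas \ref{far}, \ref{cross} and \ref{count} give
\[
\Big|\int_I\varphi\,\psi_{\theta\theta}\,dt\Big|\ls\lambda r^4\int_I\big(H^*\dot\varphi+|\dot\varphi|_p+|\varphi|/\Delta\big)\,dt\ls\lambda r^4|I||\dot\varphi|_2 .
\]
By duality $|b-b_I|_2\ls\lambda r^4$. If $r\gtrsim1$, this is immediate from $|\psi_{\theta\theta}|\ls\lambda$. So there is $C_2$ such that
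\[
\tau(\Lambda(\tau)+\lambda)\le c_0\quad\text{implies}\quad\Lambda(\tau)\le C_2\lambda.
\]
Covering an interval by three overlapping intervals of half its length shows that $\Lambda(2\tau)\le C_3\Lambda(\tau)$, with $C_3\geq1$. Put $\tau_0=c_0/((C_2C_3+1)\lambda)$. Since $\Lambda$ is finite, the hypothesis of the implication holds at $\tau=2^{-n}\tau_0$ for large $n$. If it holds at some $\tau\le\tau_0/2$, it holds at $2\tau$. Hence $\Lambda(\tau_0)\le C_2\lambda$, and \eqref{boot} is true for all $|I|\le\tau_0$. The John--Nirenberg inequality gives (i).

(ii) For the lifts which do not cross, \eqref{c2} and Schur's test bound the contribution of time $t$ by
\[
C\lambda\,\Delta(t)^{-1}\|\varphi(t)\|_{L^{p'}(\mu)}\|D(t)\|_{L^p(\mu)}.
\]
We integrate this using the inequalities of H\"older and Hardy.

For a crossing lift, apply Lemma \ref{cross} to the test function $\varphi D'$. Its derivative is
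\[
D'(t_0)\dot\varphi+\varphi(t_0)\dot D'+(D'-D'(t_0))\dot\varphi+(\varphi-\varphi(t_0))\dot D' .
\]
By Hardy's inequality, the last two terms contribute $O(|I||\dot\varphi|_{p'}|\dot D'|_p)$ to the value of $H^*$ at $t_0$. So the time integral is at most a constant times
\[
\frac{\big(H^*\dot\varphi(t_0)+|\dot\varphi|_{p'}\big)\big(|D'|_p+|I||\dot D'|_p+|I|H^*\dot D'(t_0)\big)}{V^2+\eta^2}.
\]
Consider the measure $r^{-2}(V^2+\eta^2)^{-1}d\mu\,d\mu'$ on crossing lifts. By \eqref{c1}, its marginals in $(\alpha,t_0)$ and in $(\alpha',t_0)$ are at most $C\lambda\,d\mu\,dt_0$. H\"older's inequality and the boundedness of $H^*$ finish the proof.
\end{proof}

\section{Linear Stability of the Comparison System}\label{s:lin}

\begin{theorem}\label{lin}
Let $(\xi,\zeta)$ solve the linearization of the regularized system along an admissible solution on $[t_-,t_+]$, where $t_+-t_-\le t_*$. Then
\[
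\|(\xi,\zeta)(t_+)\|_{\rm out}\ls\lambda^2e^{C\lambda(t_+-t_-)}\|(\xi,\zeta)(t_-)\|_{\rm in}.
\]
\end{theorem}

The proof occupies the rest of this section.

\subsection{Choice of Unknowns}

Labels with $r(t_-)<\eta^2$ stay in $\{r\le\eta\}$. By \eqref{G1} their displacements affect nothing else, so we drop them from the unknowns. The remaining labels stay in $\{r\ge\eta^3\}$. We add the $N$ vortices to them as atoms of $\mu$ of unit mass, and write $\|\cdot\|$ for the norm of $L^p(\mu)$. The total mass of $\mu$ is $O(\lambda)$. By Schur's test the kernel
\[
\mathcal T=1+\min(r,r')^2(|X-X'|+\eta)^{-2},
\]
taken to be $1$ if either argument is a vortex, defines an operator of norm $O(\lambda)$ on $L^p(\mu)$.

For an inner label of $z_j$ write $(\xi-\zeta_j)/Z=S+i\Theta$, and let $\mathcal K=(-\partial_\vt+i\partial_s)\cG$. Linearizing \eqref{polar} gives
\begin{multline}\label{lineq}
\dot S+i\dot\Theta=(-2i\Omega+O(\lambda))S+r^{-2}(i\psi_{s\theta}-\psi_{\theta\theta})\Theta\\
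+r^{-2}\int(\partial_{s'}\mathcal K\,S'-\partial_\vt\mathcal K\,\Theta')\,\omega_0'\,d\alpha'+\mathcal E .
\end{multline}
The integral is over the inner labels of $z_j$, and $\mathcal E$ is the variation of $\nabla^\perp\psi^{\rm rem}/Z$ at fixed $Z$.

Let $W=r^3m$, so that $|\dot W|\ls\lambda W$. We have
\begin{equation}\label{weight}
\frac{W\,r'^4}{W'\,r^4}\,\mathcal B\ls1 .
\end{equation}
Indeed $W/W'\le(r/r')^3$ if $r<r'$. If $r\ge r'$ and $\mathcal B\ne0$, then $r\le4r'$ or $r'\ge\ell$, so that $W/W'\approx(r/r')^3$. It is for this inequality that $R$ was removed from the kernel.

We split the displacement into a real angular part $D$ and a complex remainder $Q$:
\begin{equation}\label{split}
W(S+i\Theta)=iD+r^2Q .
\end{equation}
Here $D$ is defined by $D(t_-)=0$ and the linear equation
\[
\dot D=-2\Omega WS+\Big(\frac{\dot W}W+\frac{\psi_{s\theta}}{r^2}\Big)D-\frac W{r^2}\int\partial_s\partial_\vt\cG^n\,\frac{D'}{W'}\,\omega_0'\,d\alpha' ,
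\]
and $Q$ is then defined by \eqref{split}. For outer labels put $D=0$ and $Q=\xi$. For the vortices put $D=0$ and $Q=\zeta_j$. Since $2\Omega WS=(a_j/\pi)\re Q$ on inner labels, Lemma \ref{kern} gives
\begin{equation}\label{Ddot}
\|\dot D\|\ls\|Q\|+\lambda\|D\| .
\end{equation}

\subsection{Oscillation of $Q$}

\noindent{\bf Claim:} If $|I|\le\tau_0$, then
\begin{equation}\label{osc}
\|Q-Q_I\|_I\ls\lambda\|D\|_I+\lambda|I|\,\|Q\|_I .
\end{equation}

Let $\mathcal K^f=(-\partial_\vt+i\partial_s)\cG^f$. For inner labels, \eqref{lineq} becomes
\begin{equation}\label{Qdot}
\dot Q=-\frac{\psi_{\theta\theta}}{r^4}D+\frac W{r^4}\int\big(\partial_\vt^2\cG^n-\partial_\vt\mathcal K^f\big)\frac{D'}{W'}\,\omega_0'\,d\alpha'+\mathcal R .
\end{equation}
By Lemma \ref{kern} and \eqref{weight}, $|\mathcal R|\ls\lambda|Q|+\int\mathcal T|Q'|\,d\mu'+|\mathcal E|$.

By \eqref{G1}, remote labels with $r'\le\ell$ enter $\mathcal E$ only through the positions of the vortices. For labels with $r'\ge\ell$, \eqref{split} gives $r'^2|\xi'|\ls r'^2|\zeta|+|D'|+|Q'|$. We apply \eqref{G3}, together with the mean value theorem when $r\le1/4$, and obtain
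\[
|\mathcal E|\ls\int\mathcal T(|D'|+|Q'|)\,d\mu'+\lambda|\zeta|1_{r\ge1/4}.
\]
For an outer label we set $\mathcal R=\dot Q$. By \eqref{G3} it obeys this last bound with $\lambda|Q|$ added. For a vortex, \eqref{G2} gives
\begin{equation}\label{zdot}
\dot\zeta_j=\int\partial_{\theta'}F\,D'\omega_0'\,d\alpha'+\mathcal R,\qquad F=\frac{(1-\chi(r'/\ell))K(-Z')}{W'}=O(r'^{-4}),
\end{equation}
with $|\mathcal R|\ls\int(|D'|+|Q'|)\,d\mu'$. Altogether $\|\mathcal R\|\ls\lambda(\|D\|+\|Q\|)$.

To the term with $\mathcal K^f$ in \eqref{Qdot} we apply \eqref{ibp}, with the function $W\mathcal K^f/(r^4W')$, and then \eqref{weight}. In \eqref{zdot} we use $\partial_{\theta'}F=\frac d{dt}(F/\Omega')+O(\lambda r'^{-2})$. In both cases the term takes the form $\dot B+\mathcal R_1$, with
\[
|B|\ls\int|D'|\,d\mu',\qquad|\mathcal R_1|\ls\int(|\dot D'|+\lambda|D'|)\,d\mu' .
\]

Now pair $\dot Q$ with a family of test functions $\varphi$. The first term of \eqref{Qdot} is integrated by parts and estimated with Corollary \ref{key}(i):
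\[
\Big|\int_I\dot b\,r^{-4}\varphi D\,dt\Big|\ls\lambda|I||\dot\varphi|_{p'}\big(|D|_p+|I||\dot D|_p\big).
\]
The term with $\cG^n$ is estimated by Corollary \ref{key}(ii). In both cases the time dependence of the weights can be absorbed into $\varphi$ and $D$, because their logarithmic derivatives are $O(\lambda)$. Collecting all terms and using \eqref{Ddot}, we find
\[
\Big|\int\!\!\int_I\dot Q\varphi\,dt\,d\mu\Big|\ls\lambda|I|\,\|\dot\varphi\|^*_I\big(\|D\|_I+|I|\|Q\|_I\big).
\]
By duality this is \eqref{osc}. Without any integration by parts, the same equations give the crude bound
\begin{equation}\label{crude}
\|\dot Q\|\ls\lambda\|Q\|+\lambda\eta^{-6}\|D\| .
\end{equation}

\subsection{Iteration in Time}

Let $\mathcal N_I=\lambda\|D\|_I+\|Q\|_I$, and let $\tau=\min(c/\lambda,t_+-t_-)$ with $c$ a small constant. If $|I|\le\tau$ and $\tilde I\subset I$ has length at least $|I|/2$, then
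\begin{equation}\label{half}
\big|\,\|Q\|_I-\|Q\|_{\tilde I}\big|\ls\|Q-Q_I\|_I ,
\end{equation}
and the same holds for $D$. Here, and in each nested sequence of intervals below, $\mu$ is evaluated at one fixed time.

\emph{The first interval.} Let $I_k=[t_-,t_-+2^{-k}\tau]$. Since $D(t_-)=0$, \eqref{Ddot} gives $\|D\|_{I_k}\ls|I_k|\|Q\|_{I_k}$. By \eqref{osc} and \eqref{half}, $\|Q\|_{I_k}\le(1+C2^{-k})\|Q\|_{I_{k+1}}$. Multiplying these inequalities and letting $k\to\infty$ gives $\mathcal N_{I_0}\ls\|Q(t_-)\|$.

\emph{Propagation.} By \eqref{Ddot}, \eqref{osc} and \eqref{half}, $\mathcal N_I\le\mathcal N_{\tilde I}+C\lambda|I|\mathcal N_I$. So $\mathcal N_I\le2\mathcal N_{\tilde I}$ if $c$ is small. Cover $[t_-,t_+]$ by $O(1+\lambda(t_+-t_-))$ intervals of length $\tau$, each overlapping at least half of the next. This gives
\[
\mathcal N:=\mathcal N_{[t_+-\tau,t_+]}\ls e^{C\lambda(t_+-t_-)}\|Q(t_-)\| .
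\]

\emph{The last interval.} Now let $I_k=[t_+-2^{-k}\tau,t_+]$. By \eqref{Ddot}, $\lambda\sup_{I_0}\|D\|\ls\mathcal N$. Hence
\[
\|Q\|_{I_{k+1}}\le(1+C2^{-k})\|Q\|_{I_k}+C\mathcal N,
\]
so that $\|Q\|_{I_k}\ls(1+k)\mathcal N$. Choose $k\ls\lambda$ with $|I_k|\le\eta^7$. Then \eqref{crude} gives $\|Q(t_+)\|+\|D(t_+)\|\ls\lambda\mathcal N$.

Finally, by \eqref{split} we have $\|(\xi,\zeta)\|_{\rm out}\ls\|D\|+\|Q\|$. At time $t_-$ we have $|Q|=m|\xi-\zeta_j|$ on inner labels, so $\|Q(t_-)\|\ls\lambda\|(\xi,\zeta)(t_-)\|_{\rm in}$. This proves Theorem \ref{lin}.\qed

\section{Convergence to the Vortex-Wave Solution}\label{s:proof}

\subsection{Comparison With the Regularized Flow}

We let the regularization scale grow with time. Put
\[
t_k=kt_*,\qquad\eta_k=\epsilon^{21^{-k}},\qquad\lambda_k=\log(1/\eta_k),\qquad \ell_k=\eta_k^{1/3}.
\]
We decrease $t_*$ so that $Ct_*\le1/4$ for $C_0$ and for each constant $C$ which appears in an exponent in this subsection. The number of indices with $t_k\le T$ does not depend on $\epsilon$. For $t\in[t_k,t_{k+1}]$,
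\begin{equation}\label{epst}
\epsilon_t\le\eta_k^{1-C_0(t-t_k)} .
\end{equation}
By the \emph{regularized flow} we now mean the evolution which uses the parameter $\eta_k$ on $[t_k,t_{k+1}]$. Let $(\hat X,\hat z)$ be its solution with initial state $(\mathrm{id},\bar z(0))$. Let $(\tilde X,\tilde z)$ be either of the approximate solutions in Lemma \ref{mom}(iii).

\medskip\noindent{\bf Claim:} If $t\le T_\epsilon$ and $t\in[t_n,t_{n+1}]$, then
\begin{equation}\label{comp}
|\tilde z(t)-\hat z(t)|+\int|\tilde X(t)-\hat X(t)|\,d\nu\ls\lambda_n^5\,\eta_n^{1-C(t-t_n)} .
\end{equation}

We construct a continuous path of starting times and starting states. First, at time $0$, move the vortices linearly from $\bar z(0)$ to $\tilde z(0)$. Then, for $k=0,\dots,n$, let $Y^k$ be the corrector of Lemma \ref{corr} for the parameter $\eta_k$, and do three things:
\begin{itemize}
\item at time $t_k$, apply $\mathrm{id}+\varsigma Y^k$ to $(\tilde X,\tilde z)$, with $\varsigma$ increasing from $0$ to $1$;
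\item follow the corrected curve $\mathbf x(\sigma)$ for $t_k\le\sigma\le\min(t,t_{k+1})$;
\item at the last of these times, decrease $\varsigma$ from $1$ to $0$.
\end{itemize}
Evolve each state on this path from its starting time to time $t$ by the regularized flow. Suppose for now that all these solutions remain admissible. We obtain a path from $(\hat X,\hat z)(t)$ to $(\tilde X,\tilde z)(t)$, and we bound its length.

The tangent vectors are propagated by the linearized flow. On the pieces with a fixed starting time, their initial values have $\|\cdot\|_{\rm in}\ls\lambda_k\eta_k$. On the other pieces we use the Alekseev--Gr\"obner identity for the flow $\mathcal S$ of $\mathcal V$,
\[
\frac d{d\sigma}\mathcal S_{t'-\sigma}(\mathbf x(\sigma))=d\mathcal S_{t'-\sigma}\big[\dot{\mathbf x}(\sigma)-\mathcal V(\mathbf x(\sigma))\big],\qquad t'=\min(t,t_{k+1}).
\]
Apply Lemma \ref{corr}, with $\hat\epsilon$ equal to the right side of \eqref{epst}, and then Theorem \ref{lin}. At time $t'$, all tangent vectors of stage $k$ satisfy
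\[
\|\cdot\|_{\rm out}\ls\lambda_k^4\,\eta_k^{1-C(t'-t_k)}\ls\eta_k^{1/2}.
\]

Since $\ell_{l-1}\le\eta_l^2$, the seminorm $\|\cdot\|_{\rm in}$ for $\eta_l$ is at most $\eta_l^{-4}$ times the seminorm $\|\cdot\|_{\rm out}$ for $\eta_{l-1}$. By Theorem \ref{lin}, each later stage $l$ therefore multiplies the bound by at most $\eta_l^{-5}$. As $\prod_{l>k}\eta_l^{-5}\le\eta_k^{-1/4}$, a stage $k<n$ contributes $O(\eta_k^{1/4})=O(\eta_n)$ at time $t$. So the length of the path in the seminorm $\|\cdot\|_{\rm out}$ for $\eta_n$ is
\[
O\big(\lambda_n^4\eta_n^{1-C(t-t_n)}\big).
\]
This bounds $|\tilde z-\hat z|$.

For the particles, consider
\[
\Pi=X-\sum_j\chi(|X-z_j|/\ell_n)(X-z_j).
\]
Every admissible state has $\int|\Pi-X|\,d\nu\ls\ell_n^3=\eta_n$. The variation of $\Pi$ is $O(|\zeta|+|\xi|1_{r\ge\ell_n})$. By H\"older's inequality, its norm in $L^1(\nu)$ is $O(\lambda_n\|(\xi,\zeta)\|_{\rm out})$. Integrating along the path gives \eqref{comp}.

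It remains to justify admissibility. The density bound is preserved by the flow, so only the separation of the vortices is in question. If all the solutions are admissible up to time $t$, the length bound shows that their vortices lie within $o(1)$ of $\tilde z(t)$. They are then at least $18$ apart, as they are in every starting state. The vortices of admissible solutions move with bounded speed, so admissibility persists for a further fixed time. Finitely many such steps prove the claim.

\subsection{Proof of Theorem \ref{main}}

For $t\in[t_n,t_{n+1}]$ we have $21^{-n}(1-C(t-t_n))\ge e^{-C't}$ with $C'=t_*^{-1}\log21$. Apply \eqref{comp} to both approximate solutions. The triangle inequality gives, on $[0,T_\epsilon]$,
\begin{equation}\label{final}
|M-\bar z|+\int_\Sigma|X^\epsilon-\bar X|\,d\nu\ls|\log\epsilon|^5\epsilon^{\exp(-C't)} .
\end{equation}
By \eqref{final} and Lemma \ref{mom}, all the inequalities defining $T_\epsilon$ are strict for small $\epsilon$. Hence $T_\epsilon=T$.

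The labels outside $\Sigma$ occupy a set of measure $O(\epsilon^4)$. The integral of any translate of $|K|$ over such a set is $O(\epsilon^2)$, and so is the integral of either total velocity. These labels therefore add $O(\epsilon^2)$ to the integral in \eqref{final}. This bounds the second term in \eqref{rate}, which we call $\mathcal D$.

The first term is at most a constant times
\[
\mathcal D+I_\epsilon^{1/2}+\sum_j\big(|A_j-a_j|+|M_j-\bar z_j|\big),
\]
which is controlled by \eqref{final} and Lemma \ref{mom}(i). For the third term, replace $K$ by $K_\varrho$. This changes $u^\epsilon$ and $\bar u$ by $O(\varrho)$, so $\|u^\epsilon-\bar u\|_\infty\ls\varrho+\varrho^{-2}\mathcal D$. The choice $\varrho=\mathcal D^{1/3}$ completes the proof of \eqref{rate}.

Next let $\epsilon\to0$ and $t_\epsilon\to t$. Both $\omega^\epsilon(t_\epsilon)$ and $\bar\omega(t_\epsilon)$ converge weakly to $\bar\omega(t)$, and all these functions are rearrangements of $\omega_0$. Equality of the $L^2$ norms gives strong convergence in $L^2$. Equality of the $L^1$ norms then gives convergence in $L^1$, and the other exponents follow by interpolation. This proves that $\omega^\epsilon\to\bar\omega$ uniformly in time.

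Finally, suppose that $\|w^\epsilon\|_\infty\le C\epsilon^{-2}$, and test against $\phi=(c\epsilon-|x-\bar z_1(t)|)_+$. We obtain
\[
\|w^\epsilon(t)-\bar w(t)\|_{BL}\ge|a_1|c\epsilon-Cc^3\epsilon,
\]
which is the stated lower bound when $c$ is small.\qed

\end{document}
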